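\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title[Milnor--Wood inequality with Miyaoka--Yau remainder]{A Milnor--Wood inequality with Miyaoka--Yau remainder for klt varieties of general type}
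\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q30, 32M15, 14E30, 53C24}

\begin{abstract}
We prove a Milnor--Wood inequality for klt varieties of general type with a remainder term proportional to the Miyaoka--Yau defect of the canonical model. It holds for all representations into all simple Hermitian Lie groups, and its constant is independent of the group. As a consequence, a canonically polarized manifold with an almost maximal representation is a ball quotient, where the error allowed depends only on the dimension. The remainder has the optimal order, and for targets of rank one we obtain sharp constants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Toledo invariant of a representation of a complex hyperbolic lattice into a Hermitian Lie group $G$ is bounded by the rank of $G$ times the covolume \cite{BI}. For uniform lattices in dimension at least two, the representations attaining this Milnor--Wood bound were classified in \cite{Cor}, \cite{KM17} and \cite{CM}. Koziarz and Maubon \cite{KM10} showed that the bound persists on smooth varieties of general type, and that it can be attained only when the canonical model is a ball quotient. Costantini and Greb \cite[Thm.~1.1]{CG} extended this to klt varieties. Both papers require $G$ to be classical, of rank at most two, and different from $\mathrm{SO}^*(10)$. For variations of Hodge structure there are related Arakelov inequalities in any rank, see \cite{VZ}, \cite{CGT} and \cite{SA}.

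These uniformization results start from an exact equality. Here we ask what can be said about a variety that carries an \emph{almost} maximal representation. For a fixed target the Toledo invariant takes discrete values, but its quotient by $\rk(G)$ has no bounded denominator. So even a theorem valid in all ranks would leave open whether the bound can be approached on a fixed variety that is not a ball quotient. We show that it cannot, by comparing the deficit in the Milnor--Wood inequality with the deficit in the Miyaoka--Yau inequality.

Let $X$ be a complex projective klt variety of dimension $d\geq2$ with $K_X$ big and nef, and let $X_\can$ be its canonical model. Let $G$ be a connected noncompact simple Lie group of Hermitian type with finite centre. We normalize the K\"ahler form $\omega$ of its symmetric space $\cY_G$ to have minimal holomorphic sectional curvature $-1$. Following \cite{KM10} and \cite{CG}, the \emph{Toledo invariant} of $\rho\colon\pi_1(X_\reg)\to G$ is
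\[
\tau(\rho)=\frac1{4\pi}\int_X f^*\omega\wedge c_1(K_X)^{d-1}.
\]
Here $f$ is any smooth $\rho$-equivariant map from the universal cover of $X_\reg$ to $\cY_G$, and the integral is evaluated on a general pluricanonical complete intersection curve. The two deficits are
\begin{align*}
\delta(\rho)&=K_X^d-\frac{d+1}{\rk(G)}\,|\tau(\rho)|,\\
\Delta(X)&=\bigl(2(d+1)\,\widehat c_2(X_\can)-d\,K_{X_\can}^2\bigr)\cdot K_{X_\can}^{d-2},
\end{align*}
where $\widehat c_2$ is the orbifold second Chern class. The number $\Delta(X)$ is nonnegative and vanishes exactly for quasi-\'etale quotients of ball quotients, see Theorem~\ref{thm:MY}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a projective klt variety of dimension $d\ge2$ with big and nef canonical divisor, and let $m$ be a positive integer such that $mK_{X_\can}$ is Cartier and very ample. Then every representation $\rho\colon\pi_1(X_\reg)\to G$ into a simple Hermitian Lie group satisfies
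\begin{equation}\label{eq:main}
|\tau(\rho)|\le\frac{\rk(G)}{d+1}\left(K_X^d-\frac{\Delta(X)}{(2d+2)^6\,m^2}\right).
\end{equation}

In particular $|\tau(\rho)|\le\rk(G)K_X^d/(d+1)$. This last bound is attained if and only if there are a quasi-\'etale Galois cover $Z\to X_\can$ by a smooth ball quotient and a holomorphic or antiholomorphic totally geodesic embedding $\mathbb B^d\to\cY_G$, of induced holomorphic sectional curvature $-1/\rk(G)$, that is equivariant for the induced representation of $\pi_1(Z)$.
\end{theorem}

The group may be exceptional and of any rank, and $\rho$ need not be reductive. By effective base point freeness \cite{Kol} and Castelnuovo--Mumford regularity, $m$ can be chosen in terms of $d$ and the Cartier index of $K_X$. For smooth $X$ the constant in \eqref{eq:main} therefore depends only on $d$. This gives a gap theorem.

\begin{cor}\label{cor:gap}
For every $d\ge2$ there is $\varepsilon_d>0$ with the following property. Let $X$ be a smooth projective $d$-fold with ample canonical bundle. If some representation of $\pi_1(X)$ into some simple Hermitian Lie group $G$ satisfies
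\[
\frac{|\tau(\rho)|}{\rk(G)}>\frac{K_X^d}{d+1}-\varepsilon_d,
\]
then $X$ is a ball quotient.
\end{cor}

Inequality \eqref{eq:main} says that $\Delta(X)\le(2d+2)^6m^2\,\delta(\rho)$. The next theorem shows that the linear order is optimal in every dimension and every rank, and gives sharp constants in rank one. We write $\langle\,\cdot\,\rangle$ for the twist of a bundle by a $\bQ$-divisor.

\begin{theorem}\label{thm:sharp}
Let $d\ge2$.
\begin{enumerate}
\item For every $r\ge1$ there are smooth $d$-folds $X_n$ with ample canonical bundle and representations $\rho_n\colon\pi_1(X_n)\to\SU(dr,r)$ such that
\[
\delta(\rho_n)>0,\qquad \delta(\rho_n)/K_{X_n}^d\to0,\qquad \Delta(X_n)/\delta(\rho_n)\to2 .
\]
\item Let $X$ be a smooth $d$-fold with ample canonical bundle. Suppose that $\rho\colon\pi_1(X)\to\mathrm{PU}(p,1)$ admits a generically immersive, holomorphic or antiholomorphic equivariant map $f$. This is automatic if $\rho$ is reductive and $\delta(\rho)<K_X^d/d^2$. If $x\in\bQ_{\ge0}$ and $\Omega^1_X\langle xK_X\rangle$ is nef, then
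\[
\Delta(X)\le\bigl(2+2(d+1)x\bigr)\,\delta(\rho)+d\,\delta(\rho)^2/K_X^d .
\]
If $f$ contracts no divisor, then
\[
\Delta(X)\le2\,\delta(\rho)+(3d+2)\,\delta(\rho)^2/K_X^d .
\]
Both bounds are attained by double covers of ball quotients branched along smooth pluricanonical divisors.
\end{enumerate}
\end{theorem}

By (1), the number $\varepsilon_d$ in Corollary~\ref{cor:gap} cannot be replaced by a positive multiple of $K_X^d$. Two questions remain open. We do not determine the best constant in \eqref{eq:main}, and we do not know whether the dependence on $m$ can be removed when the Cartier index is unbounded.

\subsection*{Outline of the paper}
In Section~\ref{sec:back} we transfer the problem to a Higgs bundle on a smooth surface and prove the slope estimates that we need. Section~\ref{sec:main} contains the proofs of the three statements above. The central step is to attach to an almost maximal representation a divisor class on the projectivized tangent bundle that is nef up to a small vertical divisor. Its top self-intersection then bounds $c_2$ from above.

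Several ideas come from earlier work. The reduction to a maximally quasi-\'etale cover follows \cite{CG}. Evaluating the Higgs field on the tautological line is the method of \cite{KM17} and \cite{CM} on ball quotients. Upper bounds for Chern numbers were derived from the positivity of twisted cotangent bundles in \cite{Man} and \cite{DS}. For the group $E_{6(-14)}$ we use the instability flag as in \cite{RR}.

\section{Foundational material}\label{sec:back}

In this section we recall the facts about klt varieties that we use, construct the surface on which all computations take place, and collect two results on semistability.

\subsection{Klt spaces}
We start with the singular Miyaoka--Yau theorem.

\begin{theorem}[{\cite[Thm.~1.1]{GKPT1}, \cite[Thm.~1.5]{GKPT3}}]\label{thm:MY}
Let $X$ be a projective klt variety with $K_X$ big and nef. Then $\Delta(X)\ge0$. Equality holds if and only if $X_\can$ has a quasi-\'etale Galois cover by a projective manifold whose universal cover is the ball.
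\end{theorem}

The morphism $X\to X_\can$ is crepant, and it is an isomorphism over an open subset of $(X_\can)_\reg$ whose complement has codimension at least two. Hence $\rho$ induces a representation of $\pi_1((X_\can)_\reg)$ with the same Toledo invariant. A quasi-\'etale cover multiplies $K^d$, $\Delta$ and $\tau$ by its degree.

\begin{lemma}\label{lem:reduction}
In proving \eqref{eq:main} we may replace $X$ by a quasi-\'etale cover of $X_\can$, keeping the original $m$, and assume the following: $G$ is a real form of a simply connected complex group, $\rho$ is reductive, and $\rho$ factors through $\pi_1(X)$.
\end{lemma}

\begin{proof}
The Toledo invariant depends only on the projection of $\rho$ to the adjoint group. It is continuous and invariant under conjugation, and the closure of a conjugacy class contains a reductive representation. So we may assume that $G$ is adjoint and $\rho$ is reductive.

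Consider the preimage of the image of $\rho$ in the real form of the simply connected group. It is finitely generated and linear, hence residually finite, so it has a subgroup of finite index meeting the centre trivially. Thus $\rho$ lifts on a quasi-\'etale cover. By \cite[Thm.~1.5 and Sect.~8.1]{GKP1} there is a further quasi-\'etale cover on which every linear representation of the fundamental group of the regular locus factors through the fundamental group of the variety.
\end{proof}

\subsection{$G$-Higgs bundles on an auxiliary surface}
Let $\fg=\fp^-\oplus\fh\oplus\fp^+$ be the complexified Lie algebra of $G$. Here $\fh$ is the Lie algebra of the complexification $H$ of a maximal compact subgroup, and the three summands are the eigenspaces for $-1,0,1$ of a central element $\zeta\in\fh$. We normalize the invariant form $(\,,)$ so that long roots have squared length $2$. If $g$ is the dual Coxeter number, then $|\zeta|^2=\dim\fp^+/g$ and $c_1(K_{\cY_G})=\frac g{4\pi}\omega$.

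Assume the situation of Lemma~\ref{lem:reduction}, and let $\widetilde X\to X$ be a resolution that is an isomorphism over $X_\reg$. By \cite{Cor} and \cite{Sim}, there is an equivariant pluriharmonic map $f$. It gives a holomorphic principal $H$-bundle $P$ on $\widetilde X$ with $P(\fp^+)=f^*T_{\cY_G}$, and a Higgs field $\theta=\beta+\alpha$, where $\beta$ has values in $P(\fp^+)$ and $\alpha$ in $P(\fp^-)$. Every complex $G$-module $\bE$ gives a Higgs bundle $E=P(\bE)$, whose pull-back to any smooth projective curve is Higgs semistable of degree zero. By \cite[Thms.~1.1 and 1.2]{GKPT2}, this Higgs bundle is the pull-back of a locally free sheaf on $X$ with a Higgs field valued in $\Omega_X^{[1]}$.

\begin{prop}\label{prop:surface}
There are a smooth projective surface $S$, a morphism $S\to\widetilde X$ and a vector bundle $\Omega$ of rank $d$ on $S$, equal to the pull-back of $\Omega^1_X$ over $X_\reg$, with the following properties. Put $T=\Omega^*$, $K=c_1(\Omega)$ and $\deg=c_1(\,\cdot\,)\cdot K$.
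\begin{enumerate}
\item[(a)] $K$ is the pull-back of $K_X$, and it is big and semiample. The numbers $K^2$, $2(d+1)c_2(\Omega)-dK^2$ and $-\deg P(\fp^+)/g$ are obtained from $K_X^d$, $\Delta(X)$ and $\tau(\rho)$ by multiplication with one positive factor.
\item[(b)] $\Omega$ is $K$-semistable, of slope $\mu=K^2/d$.
\item[(c)] $\Omega\langle xK\rangle$ is nef for $x=2m$.
\item[(d)] $\theta$ induces a regular section of $P(\fp^+\oplus\fp^-)\otimes\Omega$ whose components $\theta_v$, $v\in T$, commute. For every $\bE$ and every morphism $C\to S$ from a smooth projective curve, $E|_C$ has degree zero, and its subsheaves preserved by all $\theta_v$ have degree at most zero.
\end{enumerate}
\end{prop}

\begin{proof}
Outside a set of codimension three, $X$ has quotient singularities. Over this open set there is a finite normal cover on which the reflexive pull-back of $\Omega^{[1]}_X$ is locally free and computes the orbifold Chern classes \cite[Sect.~3]{GKPT1}. Let $S_0\subset X$ be a general complete intersection surface of high pluricanonical divisors, and let $\widehat S$ be its preimage in the cover. Let $S$ be a resolution of $\widehat S$ that maps to $\widetilde X$, and let $\Omega$ be the pull-back of the locally free sheaf. This gives (a) and the regularity of $\theta$.

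The tangent sheaf of $X$ is $K_X$-semistable \cite{Gue}. By \cite{Fle}, so is its restriction to a general pluricanonical curve of high degree in $S_0$, and hence its pull-back to the preimage of this curve in $S$. This proves (b).

Let $C\to S$ be a curve. If it is contracted in $X$, then $\Omega|_C$ and $E|_C$ are trivial, so (c) and (d) hold along $C$. Otherwise its general point lies over the regular locus of the original canonical model, because $S_0$ has only finitely many points over the singular locus. The bundle $\Omega^1_{\bP^N}(2)$ is globally generated. Pulling back its sections through the $m$-canonical embedding shows that $\Omega(2mK)|_C$ is generically generated by global sections, hence nef. Finally, a subsheaf of $E|_C$ preserved by all $\theta_v$ is a Higgs subsheaf of the pulled-back Higgs bundle, so its degree is at most zero.
\end{proof}

From now on $K^2$, $\Delta$, $\tau$ and $\delta=K^2-(d+1)|\tau|/\rk(G)$ denote the numbers on $S$. This is harmless, since all our inequalities are homogeneous. We let $x\ge0$ be any rational number for which (c) holds, and put
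\[
y=1+(d-1)x,\qquad z=1+(d+1)x .
\]
Then $T\langle yK\rangle=\bigwedge^{d-1}\bigl(\Omega\langle xK\rangle\bigr)$ is nef, and $z\ge x+y$. As the centre of $\fh$ is spanned by $\zeta$, every $H$-module $\mathbb M$ satisfies
\begin{equation}\label{eq:degree}
\deg P(\mathbb M)=-\frac{\tr(\zeta|\mathbb M)}{|\zeta|^2}\,\tau .
\end{equation}

We call a subsheaf \emph{invariant} if all $\theta_v$ preserve it. By (d), if $E'$ is an invariant subbundle of the pull-back of $E$ to a projective variety, then $-c_1(E')$ is nef. Properties (a)--(d) survive blowing up $S$. We may therefore assume that any finitely many subspaces of the generic fibre of $E$ extend to subbundles. We omit pull-backs from the notation.

\subsection{Semistability results}
Harder--Narasimhan filtrations exist for the big and nef class $K$, and tensor products of $K$-semistable sheaves are $K$-semistable modulo torsion \cite{GKP2}.

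Suppose that $E=V\oplus W$, with ranks $p$ and $q$, and that each $\theta_v$ exchanges the summands. For a subspace $W'$ of the generic fibre of $W$ put $b(W')=\theta(W'\otimes T)\subset V$. We define a filtration $0=W_0\subset\dots\subset W_l=W$, with $V_i=b(W_i)$, by taking for $W_i$ the largest subspace $W'\supsetneq W_{i-1}$ that minimizes
\[
\frac{\dim b(W')/V_{i-1}}{\dim W'/W_{i-1}} .
\]
The function $\dim b$ is submodular, so the minimizers are closed under sums and $W_i$ exists. This is the Harder--Narasimhan filtration of a representation of the Kronecker quiver. Let $s_i$ be the minimum, $q_i=\rk W_i/W_{i-1}$ and $E_i=V_i\oplus W_i$. By maximality of the $W_i$ we have $0\le s_1<\dots<s_l\le d$.

\begin{lemma}\label{lem:kronecker}
\begin{enumerate}
\item Each $E_i$ is invariant.
\item If $s_i<d$, then $s_i\le d-1/d$.
\item For $1\le j\le l$,
\[
\deg W_j\le\mu\sum_{i\le j}\frac{s_i}{1+s_i}\,q_i+\frac{\deg E_j}{1+s_j}.
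\]
In particular $\deg W\le\frac{pq}{p+q}\,\mu$.
\end{enumerate}
\end{lemma}

For variations of Hodge structure of weight one, the last bound is the Arakelov inequality of Viehweg and Zuo \cite{VZ}.

\begin{proof}
(1) The operator $\theta_v\theta_w$ preserves $V$ and $W$ and commutes with every $\theta_u$. For general $t\in\bC$ the operator $t+\theta_v\theta_w$ is also invertible, so it preserves our canonically defined filtration. Hence $\theta_v\theta_wW_i\subset W_i$ for all $v,w$, that is, $\theta_vV_i\subset W_i$.

(2) Write $\gr W=W_i/W_{i-1}$ and $\gr V=V_i/V_{i-1}$. The map $\gr W\otimes T\to\gr V$ has a generic kernel $N\ne0$. Let $W'\subset\gr W$ be the smallest subspace with $N\subset W'\otimes T$. Then $\dim W'\le d\dim N$, so the image of $W'\otimes T$ has dimension $d\dim W'-\dim N\le(d-1/d)\dim W'$. The claim follows from the minimality of $s_i$.

(3) Suppose $s_i>0$. Denote by a superscript $\ge t$ the part of slope at least $t$ in the Harder--Narasimhan filtration with respect to $K$. Since $T$ is semistable of slope $-\mu$, the sheaf $(\gr W)^{\ge t}\otimes T$ maps into $(\gr V)^{\ge t-\mu}$. The minimality of $s_i$ gives
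\[
\frac{\rk(\gr V)^{\ge t-\mu}}{\rk\gr V}\ge\frac{\rk(\gr W)^{\ge t}}{\rk\gr W}\qquad\text{for all }t.
\]
Integrating the difference over $t$, we see that the slope of $\gr W$ exceeds that of $\gr V$ by at most $\mu$. Equivalently,
\[
\deg\gr W\le\frac{s_i}{1+s_i}\,q_i\mu+\frac{\deg E_i-\deg E_{i-1}}{1+s_i},
\]
which is also true if $s_i=0$. Now sum over $i\le j$. For $i<j$ the number $\deg E_i\le0$ appears with a positive coefficient and can be dropped. The last assertion follows by taking $j=l$, since $s/(1+s)$ is increasing and concave and $\sum s_iq_i\le p$.
\end{proof}

For the group $E_{6(-14)}$ we will use the following result instead.

\begin{theorem}[{\cite{Kem}, \cite[Sects.~12--13]{Kir}, \cite[Sect.~1]{RR}}]\label{thm:kempf}
Let $b\neq0$ be a vector in an $H$-module with $0\in\overline{Hb}$. Among the rational cocharacters $h$ for which $b$ has only weights $\ge1$, there is one of minimal norm. The parabolic subgroup $Q\subset H$ defined by the nonnegative weights of $h$ depends only on $b$, and $h$ is unique up to conjugation by $Q$. Let $Z'$ be the connected subgroup of the centralizer of $h$ whose Lie algebra is the orthogonal complement of $h$. Then the weight one part of $b$ is $Z'$-semistable. The conjugacy class of $h$ defines finitely many locally closed strata, and on each of them $Q$ depends algebraically on $b$.
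\end{theorem}

\section{The main result}\label{sec:main}

We first prove \eqref{eq:main}, then treat the equality case and the gap, and finally discuss optimality.

\subsection{The inequality}
We prove the following more precise statement on the surface $S$.

\begin{theorem}\label{thm:dichotomy}
We have $\delta\ge0$. If $\delta<K^2/(16d^3)$, then $\Delta\le(d+1)^4z\,\delta$.
\end{theorem}

Let $\bP\to S$ be the bundle of lines in $T$, let $\cO(-1)\subset T$ be the tautological line, and put $\xi=c_1(\cO(1))$. Then $\dim\bP=d+1$ and $\xi+xK$ is nef. The classes $\xi^{d-1}$, $\xi^d$ and $\xi^{d+1}$ push forward to $1$, $K$ and $K^2-c_2(\Omega)$. For a $\bQ$-divisor class $\Lambda$ on $S$, the binomial formula therefore gives
\begin{equation}\label{eq:segre}
2(d+1)\,(\xi-\Lambda)^{d+1}=-\Delta+2KU+dU^2,\qquad U:=K-(d+1)\Lambda .
\end{equation}
For $\Lambda=-xK$ we have $U=zK$, and we obtain the crude bound
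\begin{equation}\label{eq:crude}
\Delta\le(d+2)z^2K^2 .
\end{equation}
The next lemma improves on this when $\xi-\Lambda$ is almost nef for a class $\Lambda$ close to $K/(d+1)$.

\begin{lemma}\label{lem:key}
Let $\Lambda$ be a $\bQ$-divisor class and $R$ an effective $\bQ$-divisor on $S$. Assume that
\begin{enumerate}
\item[(i)] $yK-\Lambda$ is nef;
\item[(ii)] on a smooth projective modification of $\bP$ there is a $\bQ$-divisor $F$ with $0\le F\le R$ such that $\xi-\Lambda-F$ is nef.
\end{enumerate}
If $U=K-(d+1)\Lambda$ satisfies $0\le KU\le K^2$, then
\[
\Delta\le(d+2)\,KU+2d(d+1)^2z\,KR .
\]
\end{lemma}

\begin{proof}
Put $\eta=\xi-\Lambda$ and $N=\eta-F$. The classes
\[
M=\eta+zK=(\xi+xK)+(yK-\Lambda)+(z-x-y)K,\qquad M'=N+zK
\]
are nef, and $M-M'=F$ is effective. Hence $M^{d+1}\ge M'^{\,d+1}$. Since $F$ misses the general fibre over $S$, we have $\eta^{d-1}K^2=N^{d-1}K^2$. Expanding both sides gives
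\[
\eta^{d+1}+(d+1)z\,(\eta^d-N^d)K\ge N^{d+1}\ge0 .
\]
Moreover $R-F$ is effective, and $M$ and $M'$ restrict to the hyperplane class on the general fibre. Therefore
\begin{align*}
(\eta^d-N^d)K=(M^d-M'^{\,d})K&=\sum_{i=0}^{d-1}F\,M^iM'^{\,d-1-i}K\\
&\le\sum_{i=0}^{d-1}R\,M^iM'^{\,d-1-i}K=d\,KR .
\end{align*}
So $\eta^{d+1}\ge-d(d+1)z\,KR$. By the Hodge index theorem, $U^2\le(KU)^2/K^2\le KU$. The claim now follows from \eqref{eq:segre}.
\end{proof}

We now go through the classification of simple Hermitian Lie groups, beginning with the main case.

\begin{prop}\label{prop:SU}
Theorem~\ref{thm:dichotomy} holds for $G=\SU(p,q)$.
\end{prop}

\begin{proof}
Let $q=\rk(G)\le p$. By \eqref{eq:degree}, the standard module or its dual gives a Higgs bundle $E=V\oplus W$ as in Lemma~\ref{lem:kronecker}, with $\rk W=q$ and $\deg W=|\tau|$.

\emph{Step 1: the deficit controls three divisor classes.}
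Let $j$ be the last index with $s_j<d$, with $j=0$ if there is none. Put $n=q-\rk W_j$ and $e=d^2+d-1$. For $i\le j$ we have $1+s_i\le e/d$ by Lemma~\ref{lem:kronecker}(2). Since $\deg E_j\le0$, part (3) of that lemma gives
\begin{equation}\label{eq:Wj}
(d+1)\deg W_j\le(q-n)\Bigl(1-\frac1{de}\Bigr)K^2+\Bigl(1+\frac1e\Bigr)\deg E_j .
\end{equation}
If $n=0$, then $\delta\ge K^2/(de)\ge K^2/(16d^3)$ and we are done.

Suppose $n>0$, so that $j=l-1$ and $s_l=d$. Put $\overline W=W/W_j$ and $\overline V=V_l/V_j$. The Higgs field induces a generic isomorphism
\[
\overline\theta\colon\overline W\otimes T\longrightarrow\overline V .
\]
The induced Higgs field on $E_l/E_j$ vanishes on $\overline V$. Indeed, for $u\in\overline V$ and independent $v,w\in T$, commutativity shows that $\theta_wu\otimes v-\theta_vu\otimes w$ lies in the kernel of $\overline\theta$, so $\theta_vu=0$. Define
\[
A=-\tfrac1nc_1(E_j),\quad B=-\tfrac1nc_1(E_l),\quad L=\tfrac1nc_1(\overline W),\quad R=\tfrac1n\operatorname{div}(\det\overline\theta).
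\]
The classes $A$ and $B$ are nef, $R$ is effective, and
\begin{equation}\label{eq:R}
R\equiv K-(d+1)L+A-B .
\end{equation}
Substituting \eqref{eq:Wj} and \eqref{eq:R} into $\deg W=\deg W_j+n\,KL$ yields
\[
\delta\ge\frac{q-n}q\cdot\frac{K^2}{de}+\frac nq\,\delta_1,\qquad \delta_1:=KR+KB+\frac{KA}e\ge0 .
\]
In particular $\delta\ge0$. Assume now that $\delta<K^2/(16d^3)$. Then $\delta<K^2/(de)$, and the last inequality forces $\delta_1\le\delta$. Put $\Lambda=L-A$. By \eqref{eq:R} we have $U\equiv R+B+dA$, so $0\le KU\le de\,\delta_1\le K^2$.

\emph{Step 2: condition (i) of Lemma~\ref{lem:key}.}
Let $C\to S$ be a smooth projective curve, and let $W^+\subset\overline W|_C$ be the part of slope at least $y\,KC$ in the Harder--Narasimhan filtration. Then $W^+\otimes T|_C$ is nef, so its image $J\subset\overline V|_C$ has nonnegative degree. The preimage of $J\oplus W^+$ in $E_l|_C$ is invariant. Hence the degree of $W^+$ is at most $n\,AC$. The degree of $\overline W|_C/W^+$ is at most $ny\,KC$. Adding the two bounds gives $\Lambda C\le y\,KC$.

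\emph{Step 3: condition (ii) of Lemma~\ref{lem:key}.}
On $\bP$, restrict $\overline\theta$ to a map $\overline W\otimes\cO(-1)\to\overline V$. Choose a modification on which the ideal of its $n\times n$ minors becomes invertible, say equal to $\cO(-nF)$. Completing a local generator of $\cO(-1)$ to a frame of $T$ and using Laplace expansion, we see that this ideal contains $\det\overline\theta$. Hence $0\le F\le R$. The saturation of the image is a subbundle $I\subset\overline V$ with $c_1(I)=n(L-\xi+F)$. Its preimage in $E_l$ is invariant and has first Chern class $n(L-\xi+F-A)$. So $\xi-\Lambda-F$ is nef.

Lemma~\ref{lem:key} now gives
\[
\Delta\le\bigl(d+2+2d(d+1)^2z\bigr)KR+(d+2)\,KB+d(d+2)e\cdot\frac{KA}e .
\]
Each of the three coefficients is at most $(d+1)^4z$. Thus $\Delta\le(d+1)^4z\,\delta_1\le(d+1)^4z\,\delta$.
\end{proof}

\begin{prop}\label{prop:others}
Let $G$ be $\mathrm{Sp}(2n,\mathbb R)$, $\mathrm{Spin}^*(2n)$ with $n\ge4$, $\mathrm{Spin}(n,2)$ with $n\ge3$, or $E_{7(-25)}$. Then $\delta\ge K^2/16$.
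\end{prop}

\begin{proof}
In the first three cases take for $\bE$ the standard, the vector and a spin module, respectively. Then $\zeta$ has eigenvalues $\pm\frac12$, with equal multiplicity $N$. By \eqref{eq:degree} the eigenbundles have degrees $\pm N\tau/(2|\zeta|^2)$, so Lemma~\ref{lem:kronecker}(3) gives $|\tau|\le|\zeta|^2\mu$. The values of $|\zeta|^2$ are $n/2$, $n/4$ and $1$, and the ranks are $n$, $\lfloor n/2\rfloor$ and $2$.

The group $E_{7(-25)}$ has rank $3$ and $|\zeta|^2=3/2$. On the module of dimension $56$, the eigenvalues of $\zeta$ are $-\frac32,-\frac12,\frac12,\frac32$, with multiplicities $1,27,27,1$. Grouping them alternately gives two summands of rank $28$ and degrees $\pm8\tau$, which are exchanged by $\theta$. Hence $8|\tau|\le14\mu$.

In all cases $|\tau|\le\frac58\rk(G)\mu$. So $\delta\ge\bigl(1-\frac{5(d+1)}{8d}\bigr)K^2\ge K^2/16$.
\end{proof}

The remaining group $E_{6(-14)}$ has rank $2$ and $|\zeta|^2=4/3$. It needs a separate argument, because it admits maximal representations when $d=2$ \cite{CM}. Let $u\mapsto u^*$ be minus the conjugation of $\fg$ with respect to the compact form, and put $\langle u,v\rangle=(u,v^*)$.

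\begin{lemma}\label{lem:weight}
Let $G=E_{6(-14)}$. Let $b_1,\dots,b_d\in\fp^+$ have weight $1$ for $h=\sum_i[b_i,b_i^*]$. Let $a_1,\dots,a_d\in\fp^-$ have $h$-weight $-w$ and not all be zero. If $[b_i,a_j]=[b_j,a_i]$ for all $i,j$, then $w\le1$.
\end{lemma}

\begin{proof}
Consider the curvature operator $\mathcal R$ on $\fp^+\otimes\fp^+$, given by
\[
\langle\mathcal R(u\otimes v),u'\otimes v'\rangle=([u,u'^*],[v,v'^*]).
\]
Since $\fp^\pm$ are abelian, this expression is symmetric in $u,v$ and in $u',v'$. For dual bases $(e_k)$ and $(e^k)$ of $\fh$ we have $\mathcal R=\sum\ad e_k\otimes\ad e^k$. Its largest eigenvalue is thus attained on the Cartan square of $\fp^+$ and equals the squared length $2$ of the highest root, cf.~\cite{CV}.

After applying the same unitary substitution to both tuples, we may assume that the $b_i$ are mutually orthogonal. By the polydisc theorem, each $u\in\fp^+$ is unitarily conjugate to $t_1u_1+t_2u_2$, where the $t_k$ are real and the $u_k$ are unit vectors for two strongly orthogonal roots. Hence $|[u,u^*]|^2=2(t_1^4+t_2^4)\ge|u|^4$. It follows that
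\[
|b_i|^2=(h,[b_i,b_i^*])=\sum_j|[b_j,b_i^*]|^2\ge|b_i|^4,
\]
so $|b_i|\le1$.

Suppose $w>1$. Then $a_j^*$ and $b_i$ have different weights and are orthogonal. Thus $s=\frac12\sum_i(b_i\otimes a_i^*+a_i^*\otimes b_i)$ satisfies $2|s|^2=\sum|b_i|^2|a_i|^2\le\sum|a_i|^2$. Using $[b_i^*,a_j]=0$ for the first equality, we get
\[
w\sum_j|a_j|^2=\sum_{i,j}|[b_i,a_j]|^2=\sum_{i,j}\langle[b_i,a_j],[b_j,a_i]\rangle=\langle\mathcal Rs,s\rangle\le\sum_j|a_j|^2,
\]
a contradiction.
\end{proof}

\begin{prop}\label{prop:E6}
Theorem~\ref{thm:dichotomy} holds for $G=E_{6(-14)}$.
\end{prop}

\begin{proof}
Replacing $\zeta$ by $-\zeta$ if necessary, we may assume $\tau\ge0$. Let $\bE$ be the module of dimension $27$ on which $\zeta$ has eigenvalues $-\frac43,-\frac13,\frac23$. Let $E^0,E^1,E^2$ be the eigenbundles, of ranks $1,16,10$. By \eqref{eq:degree}, $\deg E^0=\tau$. If $\beta=0$, then $E^0$ is invariant, so $\tau=0$ and $\delta=K^2$. Assume therefore that $\beta\neq0$.

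\emph{Step 1: a bound for $\tau$.}
In local frames, $\beta$ takes values in $\fp^+\otimes\bC^d$, on which the centre of $H$ acts by scalars. Apply Theorem~\ref{thm:kempf} to the general value of $\beta$. The outcome does not depend on the frame of $T$. After blowing up $S$, we obtain a self-adjoint rational cocharacter $h$ and a reduction of $P$ to $Q$ for which $\beta$ has weights $\ge1$. Write $\cL_u$ for the $\bQ$-line bundle attached to a rational character $(u,\cdot)$ of $Q$. By \eqref{eq:degree}, $\deg\cL_\zeta=-\tau$.

The weight one part of $\beta$ is generically $Z'$-semistable, so some homogeneous $Z'$-invariant polynomial of degree $N>0$ does not vanish on it. The centralizer of $h$ acts on the values of all such polynomials through the character $N(h,\cdot)/|h|^2$. The dual of the space of these polynomials is a polynomial $\mathrm{GL}_d$-module of degree $N$. Evaluation thus produces a nonzero section of $\cL_{Nh/|h|^2}\otimes\Omega^{\otimes N}$. By semistability of $\Omega^{\otimes N}$,
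\[
-\deg\cL_h\le|h|^2\mu .
\]

We claim that $\alpha$ has $h$-weights $\ge-1$. At a general point let $(b_i)$ be the weight one part of $\beta$, and let $(a_i)$ be the nonzero part of $\alpha$ of lowest weight $-w$. The relations $[\beta_i,\alpha_j]=[\beta_j,\alpha_i]$ imply $[b_i,a_j]=[b_j,a_i]$. The existence of a nonzero solution $(a_i)$ of weight $-w$ is a closed condition on $(b_i)$, stable under $Z'$ and under scaling. So we may replace $(b_i)$ by a vector of minimal length in the closure of its $Z'$-orbit, which is nonzero by semistability. Then $\sum[b_i,b_i^*]$ is a positive multiple of $h$. After scaling, Lemma~\ref{lem:weight} proves the claim.

Hence $\theta$ has nonnegative weights for $\lambda=h-\zeta$. The subbundles $P(\fg)^{\ge t}$ of $\lambda$-weight at least $t$ are therefore invariant, and
\[
0\ge\int_{\mathbb R}\deg P(\fg)^{\ge t}\,dt=2g\deg\cL_\lambda ,
\]
because the Killing form equals $2g\,(\,,)$. We conclude that
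\[
\tau\le-\deg\cL_h\le|h|^2\mu .
\]

\emph{Step 2: reduction to $d=2$ and $h=\zeta$.}
Since $\beta$ has $\zeta$-weight one, $|h|^2\le|\zeta|^2=4/3$, with equality only for $h=\zeta$. This gives $\delta\ge0$ for $d=2$ and $\delta\ge K^2/9$ for $d\ge3$.

Let $d=2$ and $h\ne\zeta$. Choose a maximal torus containing $h$. Then $h$ is the shortest vector with $\chi(h)\ge1$ for all roots $\chi$ occurring in the general value of $\beta$. So it lies in the span of linearly independent roots $\chi_1,\dots,\chi_k$ of $\fp^+$ with $\chi_i(h)=1$. As $\chi_i(\zeta)=1$ too, we have $k\le5$. The number $|h|^2$ is the sum of the entries of the inverse Gram matrix of the $\chi_i$. The Gram matrix is integral, and its determinant is at most $2^5$ by Hadamard's inequality. Hence $|h|^2\le\frac43-\frac1{96}$, and $\delta\ge K^2/128=K^2/(16d^3)$.

\emph{Step 3: the normal form of $\beta$.}
We are left with $d=2$ and $h=\zeta$. Then the general value of $\beta$ is semistable for $H'=[H,H]$. Consider the holomorphic inclusions $\mathfrak{su}(2,1)\subset\mathfrak{su}(4,2)\subset\mathfrak e_{6(-14)}$, where the first is diagonal and the second is a regular subalgebra, see \cite{Iha} or \cite{CM}. The grading element of $\mathfrak{su}(4,2)$ is the orthogonal projection of $\zeta$ and has squared length $4/3$, so it equals $\zeta$. Thus $\zeta=\operatorname{diag}(\frac13,\frac13,-\frac23)$ lies in our copy of $\mathfrak{sl}_3$. Its eigenvalues on $\fg$ are $0$ and $\pm1$, so $\fg$ is a sum of trivial and adjoint $\mathfrak{sl}_3$-modules.

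Let $b=(b_1,b_2)$ be the standard basis of $\fp^+\cap\mathfrak{sl}_3$. The following two facts are immediate in the adjoint module of $\mathfrak{sl}_3$, and hence hold in $\fg$:
\begin{itemize}
\item the map $\fh\to\fp^+\oplus\fp^+$, $u\mapsto([u,b_1],[u,b_2])$, is surjective;
\item if $a_1,a_2\in\fp^-$ and $[b_1,a_2]=[b_2,a_1]$, then $a_1=a_2=0$.
\end{itemize}
By the first, the $H'$-orbit of $[b]$ in the projective space of $\fp^+\otimes\bC^2$ is open. Since $[b_1,b_1^*]+[b_2,b_2^*]=3\zeta$, the Kempf--Ness theorem \cite{KN} shows that it is also a closed subset of the semistable locus. So it is the whole semistable locus, and the general value of $\beta$ is $H$-conjugate to $b$. By the second fact, $\alpha=0$. The lowest $\zeta$-eigenline of $\bE$ has eigenvalue $-\frac43$, so it generates the $\mathfrak{sl}_3$-module $\Sym^2\bC^3$. Consequently
\[
\beta^k\colon E^0\otimes\Sym^kT\longrightarrow E^k\qquad(k=1,2)
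\]
is generically injective.

\emph{Step 4: application of Lemma~\ref{lem:key}.}
We may assume that the saturation $J_k$ of the image of $\beta^k$ is a subbundle. Let $D_k$ be the divisor of the determinant of $E^0\otimes\Sym^kT\to J_k$. Put $\Lambda=\frac12c_1(E^0)$ and $R=\frac12D_2$. Then $KU=\delta\in[0,K^2]$. The invariant subbundle $E^0\oplus J_1\oplus J_2$ has first Chern class $D_1+D_2-4U$. Hence $KR\le2\delta$.

Suppose that $\Lambda C>y\,KC$ for some curve $C\to S$. Then $E^0\otimes\Sym^kT$ is ample on $C$ for $k=0,1,2$. So $E^0|_C$ generates an invariant subsheaf of positive degree, which is impossible. This proves (i).

For (ii), choose a modification of $\bP$ on which the vanishing ideal of $E^0\otimes\cO(-2)\to J_2$ becomes an invertible ideal $\cO(-2F)$. As before, $0\le 2F\le D_2$. The saturated image is a line subbundle of class $2(\Lambda-\xi+F)$. It is invariant because $\theta$ vanishes on $E^2$, so $\xi-\Lambda-F$ is nef. Lemma~\ref{lem:key} gives $\Delta\le4\delta+72z\,\delta\le3^4z\,\delta$.
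\end{proof}

Propositions~\ref{prop:SU}, \ref{prop:others} and \ref{prop:E6} together prove Theorem~\ref{thm:dichotomy}.

\begin{proof}[Proof of \eqref{eq:main}]
If $\delta\ge K^2/(16d^3)$, then \eqref{eq:crude} gives $\Delta\le16d^3(d+2)z^2\delta$. Otherwise $\Delta\le(d+1)^4z\,\delta$ and $\delta\ge0$ by Theorem~\ref{thm:dichotomy}. With $x=2m$ we have $z\le(2d+3)m$. Since $d(d+2)\le(d+1)^2$ and $d(2d+3)\le2(d+1)^2$, in both cases $\Delta\le64(d+1)^6m^2\delta$. This is \eqref{eq:main}.
\end{proof}

\subsection{The equality case}
The remainder term reduces the equality case to the known result for lattices.

\begin{theorem}[\cite{KM17}, \cite{CM}]\label{thm:lattices}
Let $\Gamma\subset\SU(d,1)$, $d\ge2$, be a torsion-free uniform lattice, and let $\rho\colon\Gamma\to G$ satisfy $\delta(\rho)=0$. Then there is a $\rho$-equivariant holomorphic or antiholomorphic totally geodesic embedding $\mathbb B^d\to\cY_G$. Moreover, $G$ is locally isomorphic to $\SU(p,q)$ with $p\ge dq$, or $d=2$ and $G$ is of type $E_{6(-14)}$.
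\end{theorem}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
By \eqref{eq:main} and Theorem~\ref{thm:MY} we have $\delta(\rho)\ge0$, and $\delta(\rho)=0$ forces $\Delta(X)=0$. In that case Theorem~\ref{thm:MY} provides the cover $Z\to X_\can$. Passing to a further Galois cover, we may assume that $\pi_1(Z)$ lifts to $\SU(d,1)$. The induced representation has deficit zero, so Theorem~\ref{thm:lattices} provides the embedding.

Now let an equivariant holomorphic or antiholomorphic totally geodesic embedding be given, of induced holomorphic sectional curvature $-1/c$. It pulls $\omega$ back to $\pm c$ times the K\"ahler form of the ball, so $|\tau(\rho)|=c\,K_X^d/(d+1)$. Hence $\delta(\rho)=0$ if and only if $c=\rk(G)$. This gives the value of the curvature as well as the converse.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Choose $m$, depending only on $d$, such that $mK_X$ is very ample for all $X$ in question. Put $\varepsilon_d^{-1}=(d+1)(2d+2)^6m^2$. The hypothesis and \eqref{eq:main} give $\Delta(X)<1$. As $X$ is smooth, $\Delta(X)$ is a nonnegative integer. So $\Delta(X)=0$, and $X$ is a ball quotient by Yau's theorem \cite{Yau}.
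\end{proof}

\subsection{Optimality}
All examples come from one construction. Let $Y$ be the quotient of $\mathbb B^d$ by a torsion-free uniform lattice of $\SU(d,1)$. Let $\varphi\colon X\to Y$ be the double cover branched along a smooth nonempty divisor in $|2M|$, where $M$ is nef, and let $R\sim\varphi^*M$ be the ramification divisor. Then $K_X=\varphi^*K_Y+R$ is ample, and there is an exact sequence
\[
0\to\varphi^*\Omega^1_Y\to\Omega^1_X\to\cO_R(-R)\to0 .
\]
Let $\rho$ be the pull-back of the uniformizing representation. We have $\Delta(X)=\bigl(K_X^2-2(d+1)\ch_2(\Omega^1_X)\bigr)K_X^{d-2}$, as well as $2(d+1)\ch_2(\Omega^1_Y)=K_Y^2$ and $\ch_2(\cO_R(-R))=-\frac32R^2$. Hence
\begin{equation}\label{eq:double}
\delta(\rho)=R\,K_X^{d-1},\qquad\Delta(X)=2\,\delta(\rho)+(3d+2)R^2K_X^{d-2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(1)]
By \cite{Kaz} we can choose $Y$ with nonconstant Albanese map $a\colon Y\to\operatorname{Alb}(Y)$. Let $\Theta$ be very ample on $\operatorname{Alb}(Y)$. As in \cite{Par}, let $\pi_n\colon Y_n\to Y$ be a connected component of the pull-back of multiplication by $n$, with its map $a_n\colon Y_n\to\operatorname{Alb}(Y)$. The divisor $M_n=a_n^*\Theta$ is base point free, and $M_n\equiv n^{-2}\pi_n^*a^*\Theta$. Let $X_n$ be the double cover of $Y_n$ branched along a general member of $|2M_n|$.

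On $X_n$, the ratio $RK^{d-1}/K^d$ is asymptotic to a positive multiple of $n^{-2}$, while $R^2K^{d-2}/K^d=O(n^{-4})$. So \eqref{eq:double} proves the claim for $r=1$. Composing with the diagonal embedding $\SU(d,1)\to\SU(dr,r)$ multiplies both $\tau$ and the rank by $r$, and leaves $\delta$ unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(2)]
After complex conjugation and a finite \'etale cover, we may assume that $\tau(\rho)\ge0$ and that $\rho$ has values in $\SU(p,1)$. We take for $S$ a blow-up of a general complete intersection surface in $X$. We use the notation of Proposition~\ref{prop:SU}, with $q=1$.

Suppose first that $\rho$ is reductive and $\delta<K^2/d^2$. The integer $s_1$ equals $d$, for otherwise Lemma~\ref{lem:kronecker}(3) would give $\tau\le\frac{d-1}d\mu$, that is, $\delta\ge K^2/d^2$. So $\beta$ is generically injective, and commutativity gives $\alpha=0$ as before. Thus the harmonic map is holomorphic and generically immersive.

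Now let $f$ be any such map, and use it to define the Higgs bundle. Then $n=1$, $A=0$, $U=K-(d+1)L\equiv R+B$ and $KU=\delta$. On any curve, every subbundle of $\overline V$ is invariant. So $\overline V^*$ is nef, with first Chern class $L+B$. Its Segre number $c_1^2-c_2$ is nonnegative, which means $\ch_2(\overline V^*)\ge-\frac12(L+B)^2$. The transpose of $\overline\theta$ embeds $\Omega'=\overline V^*\otimes W$ into $\Omega$, and
\begin{equation}\label{eq:ch1}
\ch_2(\Omega')\ge\tfrac{d+1}2L^2-\tfrac12B^2 .
\end{equation}

Blow up $S$ until all ideals of minors of $\Omega'\to\Omega$ are invertible. The inclusion then has a local Smith normal form, whose entries define divisors $0=D_0\le D_1\le\dots\le D_d$ with sum $R$. Put $\Omega_k=\Omega'+\Omega(-D_k)$, so that $\Omega_0=\Omega$ and $\Omega_d=\Omega'$. The normal form shows that $\Omega_{k-1}/\Omega_k=\mathcal G_k(-D_{k-1})$, where $\mathcal G_k$ is a locally free quotient of rank $d-k+1$ of the restriction of $\Omega$ to the divisor $D_k-D_{k-1}$. Let $\gamma_k$ be the degree of $\mathcal G_k$ on this divisor, counted with multiplicities. By Riemann--Roch,
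\[
\ch_2(\Omega_{k-1}/\Omega_k)=\gamma_k-\tfrac{d-k+1}2\bigl(D_k^2-D_{k-1}^2\bigr).
\]
Since $\Omega\langle xK\rangle$ is nef, we have $\gamma_k\ge-(d-k+1)\,x\,K(D_k-D_{k-1})$, and so
\begin{equation}\label{eq:gamma}
\sum_k\gamma_k\ge-x\,KR\ge-x\delta .
\end{equation}
Put $D_{d+1}=B$, so that $U\equiv D_1+\dots+D_{d+1}$. Combining \eqref{eq:ch1} and \eqref{eq:gamma} with $\Delta=K^2-2(d+1)\ch_2(\Omega)$ gives
\begin{align*}
\Delta&\le K^2-(K-U)^2+(d+1)\sum_{k=1}^{d+1}D_k^2+2(d+1)x\delta\\
&=2\delta+\sum_{1\le i<k\le d+1}(D_i-D_k)^2+2(d+1)x\delta .
\end{align*}
The numbers $KD_k$ are nonnegative and add up to $\delta$. By the Hodge index theorem, the middle sum is at most $\sum_{i<k}(KD_i-KD_k)^2/K^2\le d\,\delta^2/K^2$. This is the first bound.

Suppose that $f$ contracts no divisor. We claim that \eqref{eq:gamma} then holds with $x=\delta/K^2$, which gives the second bound. On a curve contracted in $X$ the bundle $\Omega$ is trivial, so its quotients have nonnegative degree. Any other component $C$ of $R$ is the strict transform of the curve cut out by a prime divisor $\Gamma\subset X$. As $f$ is generically immersive on $\Gamma$, the conormal bundle of $\Gamma$ generates $\Omega/\Omega'$ at the general point of $C$. Thus $C$ occurs only in $D_d-D_{d-1}$, and $\mathcal G_d|_C$ receives a nonzero map from $\cO(-\Gamma)|_C$. Since $K\Gamma=KC\le\delta$ on $S$, the degree of $\mathcal G_d|_C$ is at least
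\[
-\Gamma^2\ge-(KC)^2/K^2\ge-(\delta/K^2)\,KC .
\]
This proves the claim.

Finally, consider the double cover with $M=tK_Y$ for a large integer $t$. Then $R\equiv xK_X$ with $x=t/(t+1)=\delta(\rho)/K_X^d$, and no divisor is contracted. The twist $\Omega^1_X\langle R\rangle$ is nef. Indeed, the nef bundle $\varphi^*\Omega^1_Y$ surjects onto $\Omega_X^1$ outside $R$, and $\Omega^1_X|_R$ is an extension of a quotient of $\varphi^*\Omega^1_Y$ by $\cO_R(-R)$. By \eqref{eq:double}, $\Delta(X)=2\delta(\rho)+(3d+2)x\,\delta(\rho)$, so both bounds are equalities.
\end{proof}

\end{document}
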